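# The sharp constant for spherical cap discrepancy, and the ground state energy of long-range Riesz gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Brauchart's conjecture that the minimal $L^2$ spherical cap discrepancy of $N$ points on $\mathbb S^d$ is asymptotic to $A_dN^{-1/2-1/(2d)}$. This is the case $s=-1$ of a general theorem. For all $d\ge2$ and $-2<s<d$, jellium, the uniform electron gas and periodic configurations have the same ground state energy for the Riesz interaction. This constant governs the next-order energy in $\mathbb R^d$ and on submanifolds, with a power-saving error. The equality was previously known for $s\ge d-2$.

## 1. Results

Throughout, $d\ge2$.

### 1.1 Discrepancy

Let $\mu$ be normalized surface measure on $\mathbb S^d$, and put
$$D_N^2=\min_{x_1,\dots,x_N\in\mathbb S^d}\int_{-1}^1\!\int_{\mathbb S^d}\Big(\frac{\#\{i:x_i\cdot z\ge t\}}N-\mu\{x:x\cdot z\ge t\}\Big)^2d\mu(z)\,dt .$$
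Stolarsky [St] and Beck [Be] proved $D_N\asymp N^{-1/2-1/(2d)}$. Recent work gives explicit constants in the lower bound [BB] and explicit sets of optimal order on $\mathbb S^2$ [BMO]. Brauchart [Br, Conjectures 3 and 4] conjectured that $N^{1/2+1/(2d)}D_N$ converges, and predicted the limit for $d=2$. To my knowledge, convergence was open for every $d\ge2$.

**Theorem 1.** For every $d\ge2$ there are $A_d>0$ and $\eta>0$ such that
$$D_N=A_dN^{-\frac12-\frac1{2d}}\big(1+O(N^{-\eta})\big).$$
For every lattice $\Lambda\subset\mathbb R^d$ of covolume one, with Epstein zeta function $\zeta_\Lambda(s)=\sum_{x\in\Lambda\setminus0}|x|^{-s}$ continued analytically,
$$A_d^2\le-|\mathbb B^d|\,|\mathbb S^d|^{1/d-1}\zeta_\Lambda(-1).$$
Equality holds for $E_8$ and the Leech lattice. Given the universal optimality theorem of the preprint [O1], it also holds for the triangular lattice. Then $A_2=0.44679728\ldots$, as conjectured.

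### 1.2 The general theorem

Fix $-2<s<d$. Let $g(x)=|x|^{-s}/s$, or $g(x)=-\log|x|$ if $s=0$. Write
$$E(X)=\sum_{i\ne j}g(x_i-x_j),\qquad I(\mu)=\iint g(x-y)\,d\mu(x)\,d\mu(y).$$

Let $M\subset\mathbb R^n$ be a smooth, properly embedded $d$-dimensional submanifold without boundary. The case $M=\mathbb R^d$ is allowed. Call a probability measure $\mu=p\,\mathrm{vol}_M$ *admissible* if $p$ is bounded and compactly supported, and
$$\omega(r):=\int \operatorname{osc}\big(p;M\cap B(x,r)\big)\,d\mu(x)\to0\qquad(r\to0).$$
The last condition says that $p$ is continuous $\mu$-almost everywhere. Define
$$\mathrm{Jel}_N=\inf_{X\in M^N}\Big[E(X)-2N\sum_i (g*\mu)(x_i)+N^2I(\mu)\Big],$$
$$\mathrm{UEG}_N=\inf\Big\{\mathbb E\,E(X):X\in M^N\text{ random},\ \mathbb E\sum_i\delta_{x_i}=N\mu\Big\}-N^2I(\mu).$$
These are the jellium and uniform electron gas energies. Taking expectations shows $\mathrm{Jel}_N\le \mathrm{UEG}_N$.

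To define the periodic energy, put $G_r(x)=\exp(-\pi|x|^2/r^2)$ and $c=\pi^{-s/2}\Gamma(1+s/2)>0$. Put $b=1/s$, or $b=(\gamma_{\rm Euler}+\log\pi)/2$ if $s=0$. Let $P=\{y_1,\dots,y_k\}+\Lambda\subset\mathbb R^d$ be periodic of density one, with repeated points allowed. Define $W(P)$ by
$$\Theta_r(P)=\frac1k\sum_{i=1}^k\sum_{y\in P}G_r(y_i-y),\qquad cW(P)+b=\int_0^\infty\big(\Theta_r(P)-r^d-\mathbf 1_{r<1}\big)\frac{dr}{r^{s+1}}.$$
For a lattice of covolume one, Riemann's continuation formula gives $W(\Lambda)=\zeta_\Lambda(s)/s$, or $\zeta_\Lambda'(0)$ if $s=0$.

**Theorem 2.** The number $e_{d,s}=\inf_PW(P)$ is finite. For every admissible $\mu$, both $\mathrm{Jel}_N$ and $\mathrm{UEG}_N$ equal
$$e_{d,s}\,N^{1+s/d}\int_Mp^{1+s/d}\;-\;\mathbf 1_{s=0}\,\frac Nd\int_Mp\log(Np)\;+\;o(N^{1+s/d}).\tag{1}$$
If $\omega(r)=O(r^\alpha)$ for some $\alpha>0$, the error is $O(N^{1+s/d-\eta})$ for some $\eta>0$.

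**Corollary 3.**

(a) Let $\mu$ be admissible, and suppose $g*\mu+V$ attains its minimum over $M$ at every point of $\operatorname{supp}\mu$. Then $\inf_X[E(X)+2N\sum_iV(x_i)]$ equals $N^2(I(\mu)+2\int V\,d\mu)$ plus the expression (1).

(b) Let $M$ be compact and homogeneous under isometries of $\mathbb R^n$, with normalized volume $\mu$. Then
$$\min_{X\in M^N}E(X)=I(\mu)N^2+\frac{e_{d,s}}{|M|^{s/d}}N^{1+s/d}-\mathbf 1_{s=0}\frac Nd\log\frac N{|M|}+O(N^{1+s/d-\eta}).$$

(c) For $d=8,24$ we have $e_{d,s}=W(\Lambda)$, where $\Lambda$ is $E_8$ or the Leech lattice. Given [O1], the same holds for $d=2$ and the triangular lattice.

### 1.3 Previous results and what is new

*Riesz gases.* Expansion (a) was known in $\mathbb R^d$ for $d-2\le s<d$, by work of Sandier–Serfaty, Rougerie–Serfaty and Petrache–Serfaty (see [PS1]). The asymptotics of $\mathrm{UEG}_N$ in $\mathbb R^d$ were known for $0<s<d$, and for more general densities [LLS1, CP1]. The periodic thermodynamic limit was known for $s>-1$. The three constants had been identified only for $s\ge d-2$; see [CP2, LLS2] and [Le, Theorem 40].

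Theorem 2 removes the restriction $s\ge d-2$. For admissible densities it also proves the logarithmic expansion conjectured in the introduction of [CP2].

*Manifolds.* For homogeneous $M$, the best previous result gives the order of the second term, with different upper and lower constants [BGHM]. On spheres, the limit was known only for $(d,s)=(2,0)$ [BS], with its value supplied by [O2].

Part (b) proves the expansion conjectured in [BHS, Conjecture 3] throughout $-2<s<d$, with the power saving required in [Br, Conjecture 1]. It also proves that the order-$N$ coefficient of the logarithmic energy exists on every $\mathbb S^d$.

The exponent $\eta$ obtained here is small. Nothing is claimed for $s\ge d$ or for unbounded densities. Universal optimality is used only to evaluate the constants in dimensions $2$, $8$ and $24$.

### 1.4 Method

The starting point is the scheme used by Anderson, Dostert, Grabner, Matzke and Stepaniuk [ADGMS] to bound energies on projective spaces. For lower bounds, they split the kernel into a positive short-range part and a smooth positive definite part, whose fluctuation energy can be discarded. For upper bounds, they use jittered sampling. Applied at the interparticle distance, each step loses a constant factor.

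We discard only scales far above the interparticle distance, and we apply jittered sampling only to a vanishing fraction of the mass. The two bounds then meet. They are linked by a high-pass filter, which turns pieces of a minimizer into blocks that barely interact. The filter replaces the electric-field screening of [PS1], which needs $s\ge d-2$.

We also use the IMS localization formula, pivotal sampling [DT], and the idea of a compensating fluid from [LLS2].

## 2. Preliminaries

Constants $C$ may depend on $d,s,M,\mu$, but not on $N$ or on the small parameter $\varepsilon$ below.

### Charges

A *charge* is a measure $\gamma=\sum_{i=1}^ka_i\delta_{x_i}-\tau$. Here $0<a_i\le1$, and $\tau$ is a compactly supported signed measure with $|\tau|(B(x,r))\le Cr^d$ for all $x,r$. Atoms are labelled and may coincide. Put $\|\gamma\|=\sum a_i+|\tau|(\mathbb R^n)$ and $S(\gamma)=\sum a_i^2$. For a radial kernel $f$, put
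$$\mathcal E_f(\gamma)=\sum_{i\ne j}a_ia_jf(x_i-x_j)-2\sum_ia_i(f*\tau)(x_i)+\iint f(x-y)\,d\tau\,d\tau ,$$
and write $\mathcal F=\mathcal E_g$.

Let $\gamma^\lambda$ be the push-forward of $\gamma$ under $x\mapsto\lambda x$. If $\gamma$ is *neutral*, meaning of total mass zero, then $\mathcal E_1(\gamma)=-S(\gamma)$. Hence
$$\mathcal F(\gamma^\lambda)=\lambda^{-s}\mathcal F(\gamma)+\mathbf 1_{s=0}\,S(\gamma)\log\lambda .\tag{2}$$

### Splitting the kernel

In any ambient dimension $n$,
$$Q_r(\gamma):=\iint G_r(x-y)\,d\gamma\,d\gamma=r^n\int\exp(-\pi r^2|\xi|^2)\,|\hat\gamma(\xi)|^2d\xi\ \ge0.\tag{3}$$
Let $v_R=\int_0^RG_r\,r^{-s-1}dr$ and $v=v_1$. Since $s<d$,
$$\sup_x\int(1+|x-y|)\,v(x-y)\,d|\tau|(y)\le C.\tag{4}$$
For $1\le R\le\infty$ define
$$\mathcal H_R(\gamma)=\mathcal E_v(\gamma)+\int_1^RQ_r(\gamma)\frac{dr}{r^{s+1}}.$$
This is nondecreasing in $R$. For finite $R$ it equals $\mathcal E_{v_R}(\gamma)+S(\gamma)\int_1^Rr^{-s-1}dr$.

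The identity $v+\int_1^\infty(G_r-1)r^{-s-1}dr=cg-b$ is the Gamma integral for $s>0$, and it extends analytically to $s>-2$. Therefore
$$\mathcal H_\infty(\gamma)=c\,\mathcal F(\gamma)+b\,S(\gamma)\qquad\text{for neutral }\gamma.\tag{5}$$

### Rescaling

By (2) we may dilate $M$ and assume $p\le1$. Put $L=N^{1/d}$, $M_L=LM$ and $p_L(x)=p(x/L)$. The measure $m=p_L\,\mathrm{vol}_{M_L}$ has mass $N$ and satisfies $m(B(x,r))\le Cr^d$. Let $\Sigma=\operatorname{supp}m$.

We identify a configuration $X$ with its counting measure. Let $\mathrm{Jel}'_N$ be the infimum of $\mathcal F(X-m)$ over $X\in M_L^N$. Let $\mathrm{UEG}'_N$ be the infimum of $\mathbb E\mathcal F(X-m)$ over random $X$ with $\mathbb EX=m$. Put
$$\Phi(p,e)=e\,p^{s/d}-\mathbf 1_{s=0}\,\tfrac1d\log p .$$
By (2), formula (1) says that $\mathrm{Jel}_N'/N$ and $\mathrm{UEG}_N'/N$ tend to $\int\Phi(p,e_{d,s})\,d\mu$.

### Parameters

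Fix $q$ with $\max(0,-s)<q<2$, and let $\kappa=1-q/d\in(0,1)$. For small $\varepsilon>0$ put
$$\ell=\varepsilon^{-(6d+15)/(d-s)},\qquad \rho=\varepsilon^2\ell,\qquad t=\varepsilon^3\ell,\qquad\sigma=\ell^{-3d-5},\qquad K=(-\ell/2,\ell/2)^d .$$
Note that $\ell\ge\varepsilon^{-6}$. Fix an integer $J=J(d,s)>d$ such that $\varepsilon^J\le\sigma$. In Sections 3–6, $\varepsilon$ is sufficiently small and $N$ is so large that
$$L\ge\ell^{3d+9},\qquad\omega(\ell^4/L)\le\varepsilon^4.\tag{6}$$

**Lemma 4.** Let $\gamma$ be a charge with $\|\gamma\|\le C\ell^d$, carried by a set of diameter at most $\ell^2$. Suppose that on this set
$$|x-y|\le|\Psi x-\Psi y|\le(1+\sigma)|x-y|.$$
Then $\mathcal F(\Psi_*\gamma)\le\mathcal F(\gamma)+1$ and $\mathcal H_\rho(\Psi_*\gamma)\le\mathcal H_\rho(\gamma)+1$.

*Proof.* Both $g$ and $v_\rho$ are radially decreasing, with gradient bounded by $C|x|^{-s-1}$. The atom–atom terms therefore do not increase. The other terms change by at most
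$$C\sigma\|\gamma\|\sup_x\int_{|x-y|\le\ell^2}|x-y|^{-s}d|\tau|(y)\le C\sigma\ell^{d+2(d-s)}\le1.\qquad\square$$

## 3. Rounding a measure to a configuration

**Lemma 5.** Let $\theta=\sum a_i\delta_{x_i}+u$ be carried by $\Sigma$ and have mass $N$, with $0<a_i\le 1$ and $0\le u\le2m$. Suppose that
$$u(\Sigma)+\#\{i:a_i<1\}+1\le\alpha N,\qquad\alpha\le2.$$
Then there is a random $X\in\Sigma^N$ with $\mathbb EX=\theta$ and
$$\mathbb E\mathcal F(X-m)\le\mathcal F(\theta-m)+C\alpha^\kappa N .$$

*Proof.* For each $k\ge1$, fix a cover of $\Sigma$ by $k$ Borel sets of diameter at most $C(N/k)^{1/d}$. We modify $\theta$ by random steps of two kinds.

*Jittered sampling.* Write $u=u_0+u_1+\dots+u_{k_0}$ with $k_0=\lfloor u(\Sigma)\rfloor$, as follows. For $k=k_0,\dots,1$ in turn, the unassigned mass is at least $k$. So one set of the $k$-th cover carries unassigned mass at least one. Let $u_k$ be the normalized restriction of the unassigned measure to that set. The remainder $u_0$ has mass less than one.

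Replace each nonzero $u_k$ by one atom of the same mass, placed at an independent random point with law proportional to $u_k$.

*Pivotal sampling.* Suppose $k>0$ atoms have weights in $(0,1)$. The total mass is an integer, so $k\ge2$. Two of these atoms lie within distance $C(N/(k-1))^{1/d}$; take the first such pair.

Replace their weights $a,a'$ by $a+Y,\ a'-Y$. Here $Y$ has mean zero and takes the two values $\min(1-a,a')$ and $-\min(a,1-a')$. Delete atoms of weight zero. This decreases $k$. Repeat until $k=0$.

*Energy.* Each step adds a neutral measure $\Delta$ of conditional mean zero, so $\mathbb EX=\theta$.

The conditional expectation of $\mathcal E_v(\,\cdot-m)$ does not increase. Indeed, a jittering step subtracts $\iint v\,du_k\,du_k$, and a pivotal step at $x,y$ subtracts $2v(x-y)\mathbb EY^2$.

The conditional expectation of $Q_r(\,\cdot-m)$ increases by that of $Q_r(\Delta)$. If $\Delta$ is carried by a set of diameter $D$, neutrality gives
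$$Q_r(\Delta)\le C\min(1,D^2/r^2)\le C(D/r)^q.$$
Since $q+s>0$, the step increases the expectation of $\mathcal H_\infty$ by at most $CD^q$. The total increase is at most
$$C\sum_{k\le\alpha N}(N/k)^{q/d}\le C\alpha^\kappa N.$$
Finally $S$ changes by at most $\alpha N$, so (5) completes the proof. $\square$

Taking $\theta=m$ gives
$$\mathrm{Jel}'_N\le \mathrm{UEG}'_N\le CN.\tag{7}$$

## 4. Cells and blocks

**Lemma 6.** There are disjoint open cubes $V_j\subset\mathbb R^n$, called cells, and numbers $p_j\in[\varepsilon,1]$ with the following properties. Put $\lambda_j=p_j^{-1/d}\in[1,\varepsilon^{-1/d}]$.

1. In suitable Euclidean coordinates $(x',x'')\in\mathbb R^d\times\mathbb R^{n-d}$, we have $V_j=(-\lambda_j\ell/2,\lambda_j\ell/2)^n$.
2. $M_L\cap V_j$ is the graph of a function $f_j$ over $\lambda_jK$, with $|f_j|\le1$, $|\nabla f_j|\le\sigma$, and $|\nabla^kf_j|\le C_kL^{1-k}$ for $k\ge2$.
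3. $p_j\le p_L\le(1+\varepsilon^2)p_j$ on $M_L\cap V_j$.
4. $m(\bigcup_jV_j)\ge(1-C\varepsilon)N$.

*Proof.* Tile $\mathbb R^n$ by cubic boxes of side $\ell^3$. By averaging over translations, we may assume that the mass within distance $\ell^2$ of their faces is at most $CN/\ell$.

Discard the boxes of zero mass. Discard those on which $p_L$ oscillates by more than $\varepsilon^3$; by (6), they carry mass at most $\varepsilon N$. Of the rest, discard those on which $\inf p_L<\varepsilon$; they carry mass at most $2\varepsilon\,\mathrm{vol}(\Sigma)\le C\varepsilon N$.

In each remaining box, let $p_*=\inf p_L$ and choose a point of $\Sigma$. Within distance $L/C$ of that point, $M_L$ is a graph over its tangent plane, with $k$-th derivatives $O(L^{1-k})$. This is uniform because $\operatorname{supp}\mu$ is compact. Within the box, the graph has slope at most $C\ell^3/L\le\sigma$ and height at most $C\ell^6/L\le1$.

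Tile the tangent plane by cubes of side $p_*^{-1/d}\ell$, and thicken each to a concentric $n$-cube. Keep those contained in the box, and give them $p_j=p_*$. Their diameters are less than $\ell^2$, so only mass near the faces is lost. $\square$

It follows that
$$1\le\frac{m(aV_j)}{a^d\ell^d}\le1+2\varepsilon^2\qquad(\tfrac12\le a\le1),\tag{8}$$
where $aV_j$ is the concentric dilate.

Suppose $|e|\le C$. On $(0,1]$ we have $|\Phi|+p|\partial_p\Phi|\le Cp^{-q/d}$. Hölder's inequality gives $\int_Ap^{-q/d}d\mu\le C\mu(A)^\kappa$ for every Borel set $A$. So for any family of at least $(1-C\varepsilon)N/\ell^d$ cells,
$$\ell^d\sum_j\Phi(p_j,e)=N\!\int\Phi(p,e)\,d\mu+O(\varepsilon^\kappa N),\qquad \ell^d\sum_jp_j^{-q/d}\le CN.\tag{9}$$

**Definition.** A *block* is a charge $\beta=\sum_{i=1}^ka_i\delta_{x_i}-h\,dx$ on $\mathbb R^d$, supported in $(1-\varepsilon)K$, such that:

- **(B1)** $|h|\le1-\varepsilon$.
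- **(B2)** $k\le\ell^d$, and at least $(1-7d\varepsilon)\ell^d$ of the $a_i$ equal $1$.
- **(B3)** $\big|\int F\,d\beta\big|\le\ell^d\rho^{2J}\sup_{(1-\varepsilon)K}|\nabla^{2J}F|$ for all smooth $F$.

Blocks are neutral by (B3). Put
$$e(\varepsilon)=\inf_\beta\ \ell^{-d}\mathcal F(\beta).$$
This number does not depend on $M$, $\mu$ or $N$. By (3)–(5), $e(\varepsilon)\ge-C$.

We record a consequence of (2). Let $\beta$ be neutral and satisfy (B2). Let $|e|\le C$ and $\lambda\in\{\lambda_j,\lambda_j/(1+\varepsilon)\}$. Then $\lambda^{-s}\le Cp_j^{-q/d}$, and
$$\mathcal F(\beta^\lambda)=\lambda^{-s}\big(\mathcal F(\beta)-e\ell^d\big)+\ell^d\Phi(p_j,e)+O(\varepsilon\ell^dp_j^{-q/d}).\tag{10}$$

Fix a smooth even probability density $\varphi$ on $\mathbb R^d$, supported in the unit ball, with $\hat\varphi\ge0$. Write $\varphi_r=r^{-d}\varphi(\cdot/r)$. The next lemma produces a block whose full energy is bounded by the truncated energy of a given charge.

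**Lemma 7 (filtering).** Let $1\le\lambda\le\varepsilon^{-1/d}$. Let $\gamma=\sum a_i\delta_{x_i}-h\,dx$ be a charge supported in $(1-3\varepsilon)\lambda K$ that satisfies (B2) and
$$0\le h\le(1+2\varepsilon^2)\lambda^{-d},\qquad\|\varphi_t*\gamma\|_\infty\le\varepsilon^3 .$$
Then there is a block $\beta$ with
$$\mathcal H_\infty\big(\beta^{\lambda/(1+\varepsilon)}\big)\le\mathcal H_\rho(\gamma)+C\varepsilon\ell^d .$$

*Proof.* Put $\tilde\gamma=(\delta_0-\varphi_t)^{*J}*\gamma$. Then $\tilde\gamma-\gamma$ is a function supported in $\lambda K$ and bounded by $2^J\varepsilon^3\le C\varepsilon^2\lambda^{-d}$. Since $v$ is integrable on $\mathbb R^d$,
$$\mathcal E_v(\tilde\gamma)\le\mathcal E_v(\gamma)+C\varepsilon^2\ell^d.$$

We have $0\le1-\hat\varphi_t(\xi)\le\min(1,Ct^2|\xi|^2)$. So (3) gives both
$$Q_r(\tilde\gamma)\le Q_r(\gamma)\qquad\text{and}\qquad Q_r(\tilde\gamma)\le C\ell^{2d}(t/r)^{4J}.$$
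Use the first bound for $r\le\rho$. By the second, the scales $r>\rho$ contribute at most $C\ell^{2d+2}\varepsilon^{4J}\le1$. Thus $\mathcal H_\infty(\tilde\gamma)\le\mathcal H_\rho(\gamma)+C\varepsilon\ell^d$.

It remains to check that $\beta=\tilde\gamma^{(1+\varepsilon)/\lambda}$ is a block. Its weights are unchanged, which gives (B2). Its density is bounded by $(1+C\varepsilon^2)(1+\varepsilon)^{-d}\le1-\varepsilon$, which gives (B1).

Moreover $\beta=(\delta_0-\varphi_{t'})^{*J}*\gamma'$, where $t'\le2t$, $\|\gamma'\|\le3\ell^d$, and $\gamma'$ is supported in $(1-2\varepsilon)K$. This gives the support condition. Since $\varphi$ is even, Taylor's formula gives
$$|F-\varphi_{t'}*F|(x)\le Ct^2\sup_{B(x,t')}|\nabla^2F|.$$
Iterating $J$ times proves (B3), because $Ct^{2J}\le\rho^{2J}$. $\square$

## 5. The lower bound

**Proposition 8.** We have $|e(\varepsilon)|\le C$ and
$$\mathrm{Jel}'_N\ge N\int\Phi(p,e(\varepsilon))\,d\mu-C\varepsilon^\kappa N .$$

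*Proof.* By (7), it suffices to consider $\nu=X-m$ with $\mathcal F(\nu)\le CN$. Then (4) and (5) give
$$\sum_{i\ne j}v(x_i-x_j)+\int_1^\infty Q_r(\nu)\frac{dr}{r^{s+1}}\le CN.\tag{11}$$

**Step 1: fluctuations at scale $r$.** On $\mathbb R^n$ put $\mathcal D_r=(1-r^2\Delta)^n$ and $U_r=\mathcal D_r^{-1}\nu\in L^1\cap L^2$. We claim that
$$r^n\|U_r\|_2^2\le CNr^s\qquad(r\ge1).\tag{12}$$

First take $r=1$. The kernel of $\mathcal D_1^{-2}$ is bounded and decays exponentially. So $\|U_1\|_2^2\le C\sum_A(X(A)^2+m(A)^2)$, summed over unit lattice cubes $A$. This is at most $CN$ by (11), since $v$ has a positive lower bound on $\{|x|\le\sqrt n\}$.

In general, the left side of (12) equals
$$\int r^n(1+4\pi^2r^2|\xi|^2)^{-2n}|\hat\nu(\xi)|^2d\xi .$$
The region $|\xi|>1$ contributes at most $Cr^{-3n}\|U_1\|_2^2\le CNr^s$. The region $|\xi|\le1$ contributes at most $Cr^s\int_{|\xi|\le1}|\xi|^{s-n}|\hat\nu|^2d\xi$. By (3), this last integral is at most a constant times the integral in (11). This proves (12).

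**Step 2: good cells.** Call $V_j$ *good* if $t^n\int_{V_j}U_t^2\le\varepsilon^8t^{2d}$. By (12) and the definition of $\ell$, the number of other cells is at most
$$CNt^{s-2d}\varepsilon^{-8}=C\frac N{\ell^d}\,\varepsilon^{7+3s}\le C\varepsilon\frac N{\ell^d}.$$
For the rest of the proof, $j$ ranges over good cells.

Let $F\in C_c^\infty(V_j)$ satisfy $|\nabla^kF|\le Ct^{-k}$ for $0\le k\le2n$. Suppose the projection of its support to the $x'$-plane has volume at most $A$. Multiplying $F$ by a cutoff in $x''$ at scale $t$ does not change $\int F\,d\nu$, because $|f_j|\le1$. After this, its support has volume at most $CAt^{n-d}$. Cauchy–Schwarz in $\int F\,d\nu=\int(\mathcal D_tF)U_t$ then gives
$$\Big|\int F\,d\nu\Big|\le C\varepsilon^4(At^d)^{1/2}.\tag{13}$$
Apply this to smooth cutoffs between concentric cubes, with $A\le\ell^d/\varepsilon$. Together with (8), it gives
$$\begin{aligned}X((1-5\varepsilon)V_j)&\ge m((1-6\varepsilon)V_j)-\varepsilon^3\ell^d\ge(1-7d\varepsilon)\ell^d,\\ X((1-4\varepsilon)V_j)&\le m((1-3\varepsilon)V_j)+\varepsilon^3\ell^d\le\ell^d.\end{aligned}\tag{14}$$

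**Step 3: localization.** Choose smooth $\vartheta_j:\mathbb R^n\to[0,\pi/2]$, supported in $(1-4\varepsilon)V_j$ and equal to $\pi/2$ on $(1-5\varepsilon)V_j$, with $|\nabla^k\vartheta_j|\le C_k(\varepsilon\ell)^{-k}$. Put
$$\chi_j=\sin\vartheta_j,\qquad\chi_0=\cos\sum_j\vartheta_j,\qquad\Omega(x,y)=1-\sum_j\chi_j(x)\chi_j(y)\in[0,1].$$
We claim that
$$\mathcal H_\infty(\nu)\ge\mathcal H_\rho(\nu)\ge\sum_j\mathcal H_\rho(\chi_j\nu)-C\varepsilon N.\tag{15}$$
The first inequality follows from (3).

For the short-range part of the second, $v\Omega\ge0$ gives
$$\mathcal E_v(\nu)-\sum_j\mathcal E_v(\chi_j\nu)\ge-2\sum_i\int v(x_i-y)\,\Omega(x_i,y)\,dm(y).$$
If $\chi_j(x_i)=1$ for some $j$, then $\Omega(x_i,y)\le C|x_i-y|/(\varepsilon\ell)$, so the $i$-th integral is at most $C\varepsilon$ by (4). By (14) there are at most $C\varepsilon N$ other indices, and each contributes at most $C$. The right side is therefore at least $-C\varepsilon N$.

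Now let $1\le r\le\rho$, and write $\Omega(x,y)=\chi_0(x)\chi_0(y)+R(x,y)$. Then
$$Q_r(\nu)-\sum_jQ_r(\chi_j\nu)=Q_r(\chi_0\nu)+\iint G_r(x-y)R(x,y)\,d\nu\,d\nu ,$$
and $Q_r(\chi_0\nu)\ge0$. The function $R$ vanishes on the diagonal, and its derivatives of order $k$ are $O((\varepsilon\ell)^{-k})$. Hence
$$\big|\mathcal D_{r,x}\mathcal D_{r,y}\big[G_r(x-y)R(x,y)\big]\big|\le C\frac r{\varepsilon\ell}\,G_{2r}(x-y).$$
Substitute $\nu=\mathcal D_rU_r$ and integrate by parts. By Young's inequality and (12), the double integral is at most $CNr^{s+1}/(\varepsilon\ell)$ in absolute value. Integrating against $r^{-s-1}dr$ over $[1,\rho]$ gives at most $CN\rho/(\varepsilon\ell)=C\varepsilon N$. This proves (15).

**Step 4: extracting blocks.** In the coordinates of $V_j$, let $\gamma_j$ be the push-forward of $\chi_j\nu$ under $x\mapsto(1+\sigma)x'$. This map satisfies the hypothesis of Lemma 4 on the graph, so $\mathcal H_\rho(\gamma_j)\le\mathcal H_\rho(\chi_j\nu)+1$.

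The charge $\gamma_j$ satisfies the hypotheses of Lemma 7 with $\lambda=\lambda_j$. The support and density bounds follow from Lemma 6, and (B2) follows from (14). Applying (13) to $F(x)=\chi_j(x)\,\varphi\big((y-(1+\sigma)x')/t\big)$, with $A\le Ct^d$, gives
$$|\varphi_t*\gamma_j(y)|\le C\varepsilon^4\le\varepsilon^3.$$

Let $\beta_j$ be the resulting blocks. We have $\sum_jS(\beta_j)=N+O(\varepsilon N)$. So (15), Lemma 7 and (5) give
$$\mathcal F(\nu)\ge\sum_j\mathcal F\big(\beta_j^{\lambda_j/(1+\varepsilon)}\big)-C\varepsilon N.\tag{16}$$

Apply (16) first to the uniform measure on $[0,1]^d$, where all $\lambda_j=1$. Since $\mathcal F(\nu)\le CN$, it shows that blocks exist and that $e(\varepsilon)\le C$. For general $\mu$, combine (16) with (10) and (9), taking $e=e(\varepsilon)$. $\square$

## 6. The upper bound and existence of the limit

**Proposition 9.** We have
$$\mathrm{UEG}'_N\le N\int\Phi(p,e(\varepsilon))\,d\mu+C\varepsilon^\kappa N .$$

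*Proof.* Take a block $\beta$ with $\mathcal F(\beta)\le(e(\varepsilon)+\varepsilon)\ell^d$.

**Step 1: making the mean zero.** Let $w=\varepsilon\ell/4$, and let $Z$ be a random vector with density $\varphi_w$. Put
$$\beta'=\beta*(\delta_Z-\varphi_w),$$
so that $\mathbb E\beta'=0$. By (B3), $\|\beta*\varphi_w\|_\infty\le C\varepsilon^{2J-d}\le\sigma$.

Thus $\beta'$ is supported in $K'=(1-\varepsilon/2)K$, satisfies (B2), and has diffuse density bounded by $1$ in absolute value. It satisfies (B3) with an extra factor $2$ and with the supremum taken over $K'$. Also
$$\mathcal F(\beta')\le\mathcal F(\beta)+C\sigma\ell^{2d+2}\le\mathcal F(\beta)+1.$$

**Step 2: one copy in every cell.** Put $\psi_j(x)=(\lambda_jx,f_j(\lambda_jx))$ and $\beta_j=(\psi_j)_*\beta'$. By Lemma 4, (10) and (9),
$$\sum_j\mathcal F(\beta_j)\le N\int\Phi(p,e(\varepsilon))\,d\mu+C\varepsilon^\kappa N.\tag{17}$$

For $i\ne j$, let $R_{ij}$ be the distance between $\psi_i(K')$ and $\psi_j(K')$. Then $R_{ij}\ge w$. For $x,y\in K'$, the vector $z=\psi_i(x)-\psi_j(y)$ has $|z|\le CL$. So the $k$-th derivatives of the graph maps $x'\mapsto(x',f_j(x'))$ are $O(|z|^{1-k})$ for $k\ge1$. Also $|\nabla^kg(z)|\le C_k|z|^{-s-k}$ for $k\ge1$, and $\lambda_i,\lambda_j\le\varepsilon^{-1/2}$. The chain rule gives
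$$\big|\nabla_x^{2J}\nabla_y^{2J}g(\psi_i(x)-\psi_j(y))\big|\le C\varepsilon^{-2J}R_{ij}^{-s-4J}.$$

Apply (B3) in each variable. For fixed $i$ and $R\ge w$, at most $CR^d$ indices $j$ have $R_{ij}\le R$, by (8) and the bound on $m$ of balls. Summing dyadically,
$$\sum_{j\ne i}\Big|\iint g(x-y)\,d\beta_i\,d\beta_j\Big|\le C\ell^{2d}\rho^{4J}\varepsilon^{-2J}w^{d-s-4J}\le C\ell^{3d+2}\varepsilon^{2J}\le1.$$
There are at most $N/\ell^d$ cells. So $\mathcal F(\sum_j\beta_j)$ also obeys the bound in (17), for every value of $Z$.

**Step 3: rounding.** Put $\theta=m+\sum_j\beta_j$. It has mass $N$, is carried by $\Sigma$, and satisfies $\mathbb E\theta=m$.

The diffuse part of $\beta_j$ has density at most $\lambda_j^{-d}=p_j\le p_L$ in absolute value. So the diffuse part $u$ of $\theta$ satisfies $0\le u\le2m$. By (B2) and Lemma 6, $\theta$ has at least $(1-C\varepsilon)N$ atoms of weight one and at most $C\varepsilon N$ other atoms. In particular $u(\Sigma)\le C\varepsilon N$.

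Apply Lemma 5 conditionally on $Z$, with $\alpha=C\varepsilon$. The resulting $X$ has $\mathbb EX=m$ and the required expected energy. $\square$

Propositions 8 and 9 show that, under (6),
$$\frac{\mathrm{Jel}'_N}N,\ \frac{\mathrm{UEG}'_N}N=\int\Phi(p,e(\varepsilon))\,d\mu+O(\varepsilon^\kappa).\tag{18}$$
Apply (18) to the unit cube with two values $\varepsilon,\varepsilon'$ and a single large $N$. This gives $|e(\varepsilon)-e(\varepsilon')|\le C(\varepsilon^\kappa+\varepsilon'^\kappa)$. Hence $e(\varepsilon)=e_*+O(\varepsilon^\kappa)$ for a finite number $e_*$ depending only on $d$ and $s$.

Letting $N\to\infty$ and then $\varepsilon\to0$ in (18) proves (1) with $e_*$ in place of $e_{d,s}$. If $\omega(r)=O(r^\alpha)$, then (6) holds with $\varepsilon$ a small negative power of $N$. This gives the power saving.

## 7. Identification of the constant

To complete the proof of Theorem 2, we show that $e_*=\inf_PW(P)$.

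**Proof that $e_*\le W(P)$.** Assume $W(P)<\infty$, and let constants depend on $P$. The periodic measure $\nu_P=\sum_{y\in P}\delta_y-dx$ has mean zero and bounded Fourier coefficients. So it is $\Delta^d$ of a bounded periodic function, and
$$\Big|\int F\,d\nu_P\Big|\le C\|\Delta^dF\|_1\qquad(F\in C_c^\infty(\mathbb R^d)).\tag{19}$$

Let $\chi$ be the cutoff from Step 3 of Section 5 for the cube $K$, and put $\gamma=\chi\nu_P$. For small $\varepsilon$, (19) gives the counts (14) and the bound $\|\varphi_t*\gamma\|_\infty\le Ct^{-2d}\le\varepsilon^3$. So Lemma 7 applies with $\lambda=1$.

For $1\le r\le\rho$, (19) also gives $|G_{r/\sqrt2}*\gamma|\le Cr^{-2d}\,G_r*\mathbf 1_K$. Therefore
$$Q_r(\gamma)=(2/r)^d\|G_{r/\sqrt2}*\gamma\|_2^2\le C\ell^dr^{-3d}.$$

The kernels $G_r$ and $v$ decay rapidly, and $\chi=1$ on $(1-5\varepsilon)K$. So as $\varepsilon\to0$, with $r$ fixed,
$$\ell^{-d}Q_r(\gamma)\to\Theta_r(P)-r^d,\qquad\ell^{-d}\mathcal E_v(\gamma)\to\int_0^1\big(\Theta_r(P)-r^d-1\big)\frac{dr}{r^{s+1}}.$$
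Dominated convergence gives $\ell^{-d}\mathcal H_\rho(\gamma)\to cW(P)+b$. Now Lemma 7, (5) and (2) give $e_*\le W(P)$.

**Proof that $\inf_PW(P)\le e_*$.** Let $m$ be Lebesgue measure on $[0,L]^d$. Let $X$ be a random $N$-point configuration with $\mathbb EX=m$ and finite expected energy, and put $\nu=X-m$.

Let $T$ be a large integer multiple of $L$. Place independent copies of $X$ in the subcubes of side $L$ of $[0,T]^d$, and extend periodically. This gives a random periodic configuration $P_T$ of density one. Distinct copies of $\nu$ are independent with mean zero, so their cross terms vanish in expectation. Hence
$$\mathbb E\,\Theta_r(P_T)-r^d=\frac1N\,\mathbb E\Big[Q_r(\nu)+\iint\Psi_r(x-y)\,d\nu\,d\nu\Big],\qquad\Psi_r(x)=\sum_{z\in T\mathbb Z^d\setminus0}G_r(x+z).$$

Since $\nu$ is neutral, affine functions of $x-y$ integrate to zero. So the double integral is at most $C_N\sup_{|x|\le\sqrt dL}|\nabla^2\Psi_r(x)|$ in absolute value. For $r\le T$, this supremum is at most $Cr^{-2}\exp(-T^2/(Cr^2))$. For $r\ge T$, it is at most $Cr^{-2}$ by Poisson summation.

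The integral of these bounds against $r^{-s-1}dr$ is $O(T^{-s-2})$, which tends to zero. By (5), $\mathbb EW(P_T)\to\mathbb E\mathcal F(\nu)/N$ as $T\to\infty$. Thus $\inf_PW(P)\le\mathrm{UEG}'_N/N$, and the right side tends to $e_*$. Theorem 2 is proved. $\square$

## 8. Proofs of Corollary 3 and Theorem 1

**Corollary 3(a).** The minimum of $g*\mu+V$ equals $I(\mu)+\int V\,d\mu$. So
$$E(X)+2N\sum_iV(x_i)-N^2\Big(I(\mu)+2\int V\,d\mu\Big)\ge\mathcal F(X-N\mu),$$
with equality when $X\subset\operatorname{supp}\mu$. The infimum of the left side therefore lies between $\mathrm{Jel}_N$ and $\mathrm{UEG}_N$.

**Corollary 3(b).** Here $g*\mu$ is constant on $M$, $p=1/|M|$ and $\omega=0$. Apply (a) with $V=0$.

**Corollary 3(c).** Universal optimality of a lattice $\Lambda$ says that it minimizes energy per point, among configurations of the same density, for every completely monotone function of squared distance. It is proved in [CKMRV] for $E_8$ and the Leech lattice, and in [O1] for the triangular lattice.

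In particular, $\Theta_r(P)\ge\Theta_r(\Lambda)$ for all $r>0$ and all periodic $P$ of density one. Repeated points are covered by continuity. Integrating in $r$, as in [PS2], gives $W(P)\ge W(\Lambda)$. $\square$

**Theorem 1.** Take $s=-1$, so that $g(x)=-|x|$, and take $M=\mathbb S^d$. Stolarsky's invariance principle [St], in the normalization of [Br], states that
$$D_N^2=\frac{|\mathbb B^d|}{|\mathbb S^d|}\Big(\iint|x-y|\,d\mu\,d\mu-\max_X\frac1{N^2}\sum_{i,j}|x_i-x_j|\Big).$$
By Corollary 3(b),
$$D_N^2=|\mathbb B^d|\,|\mathbb S^d|^{1/d-1}\,e_{d,-1}\,N^{-1-1/d}+O(N^{-1-1/d-\eta}).$$
Beck's bound $D_N\ge c_dN^{-1/2-1/(2d)}$, with $c_d>0$ [Be], shows that $e_{d,-1}>0$. This proves the asymptotic formula, with
$$A_d^2=|\mathbb B^d|\,|\mathbb S^d|^{1/d-1}e_{d,-1}.$$
Finally $e_{d,-1}\le W(\Lambda)=-\zeta_\Lambda(-1)$, with equality in the cases of Corollary 3(c). The numerical value for the triangular lattice is computed in [Br]. $\square$
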